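\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem 5.1}
\newtheorem*{thmG}{Theorem 6.1}
\newtheorem*{thmL}{Theorem 6.2}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Matrix wreath products and simple groups of Golod type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq 2$ we construct a finitely generated infinite simple group in which any $d$ elements generate a finite subgroup. It is derived from a simple algebra, which we obtain by iterating matrix wreath products. In \S\ref{S5} we show that over every field there is a $(d+1)$-generated infinite dimensional simple algebra all of whose $d$-generated subalgebras are finite dimensional.
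\end{abstract}

\maketitle

\section{Main Results}\label{S1}

E. S. Golod \cite{Go1}, \cite{Go2} solved the problems of Kurosh and Burnside in a strong form. Call a group (resp. an algebra) \underline{$d$-finite} if any $d$ of its elements generate a finite subgroup (resp. a finite dimensional subalgebra). Thus $1$-finite means periodic (resp. algebraic), and $2$-finite groups are known as binary finite. For every $d$, Golod found $(d+1)$-generated $d$-finite algebras of infinite dimension and $(d+1)$-generated $d$-finite infinite groups. His algebras are residually nilpotent and his groups are residually finite.

Can a finitely generated infinite $d$-finite group be simple? Equivalently, can it fail to have a nontrivial finite quotient?

For $d=1$ there are the $2$-generated groups of A. Yu. Olshanskii \cite{Ol} and the groups of intermediate growth of V. Nekrashevych \cite{Ne}. V. S. Guba \cite{Gu} found a finitely generated simple group that is not $2$-generated, but its $2$-generated subgroups are free. To our knowledge the question has remained open for every $d\geq2$. We answer it, together with its analogues for associative and Lie algebras.

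On the side of algebras, the known results also concern $d=1$. Finitely generated infinite dimensional algebraic algebras that are primitive were found by J. Bell and L. Small \cite{BS} and by J. Bell, L. Small, and A. Smoktunowicz \cite{BSS}. A. Alahmadi, H. Alsulami, S. K. Jain, and E. Zelmanov \cite{AAJZ} turned these examples into embedding theorems by means of matrix wreath products. None of these algebras is simple. A recent preprint of OpenAI \cite{OA} gives a $2$-generated infinite dimensional algebraic division algebra over a countable field of characteristic zero. No division algebra of characteristic zero can serve for $d\geq3$; see the remark in \S\ref{S5}.

In \S\ref{S2}--\ref{S4} we use matrix wreath products to pass from a finite dimensional irreducible representation of a free algebra to a larger one, in which any $d$ elements of bounded degree generate a small subalgebra. In \S\ref{S5} we iterate this step.

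\begin{thmA}
Let $F$ be a field and let $d\geq2$. There exists a $(d+1)$-generated infinite dimensional simple $F$-algebra with $1$ that is $d$-finite.
\end{thmA}

In \S\ref{S6} we turn to elementary matrices over these algebras.

\begin{thmG}
For every $d\geq2$ there exists a finitely generated infinite simple $d$-finite group. It can be chosen to have Kazhdan's property (T) and to contain a copy of every countable locally finite group.
\end{thmG}

\begin{thmL}
Let $F$ be a field and let $d\geq2$. There exists a finitely generated infinite dimensional simple Lie $F$-algebra that is $d$-finite.
\end{thmL}

The main difficulty is that our algebras must not become $2$-generated, although sufficiently large matrix algebras over a finitely generated algebra are $2$-generated (V. T. Markov; see \cite[\S5]{AAJZ}). We therefore impose only \emph{products of two} relations of the current representation, and afterwards change the representation only by operators of small rank. Such products place few conditions on first order deformations. A representation of dimension $k$ then keeps almost $dk^2$ deformation parameters, whereas $d$ elements control only about $(d-1)k^2$ of them. This gap lets us repeat Golod's argument at every stage.

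The one-row matrices $c_\gamma$, with $\gamma$ vanishing in small degrees, are taken from \cite{AAJZ} and go back to \cite{BS}, \cite{BSS}. Imposing relations at a small cost is in the spirit of the periodic groups of positive rank gradient of D. Osin \cite{Os} and J.-C. Schlage-Puchta \cite{SP}. Ranks along a sequence of finite dimensional representations are also used by V. Gubarev \cite{Gb} in his construction of a simple nil ring.

\section{Matrix wreath products and small subalgebras}\label{S2}

Fix a field $F$, its algebraic closure $K$, and integers $d\geq2$, $m=d+1$. Associative algebras have $1$, and subalgebras and homomorphisms respect it. Tensor products are over $K$ unless marked otherwise.

Let $R=F\langle x_1,\dots,x_m\rangle$ be the free algebra and let $R(e)$ be the span of the words of length $\leq e$. A subalgebra of $R$ has \underline{level $e$} if it is generated by at most $d$ elements of $R(e)$.

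By a \underline{representation} we mean a homomorphism of $F$-algebras $\rho:R\to\End_K(V)$, where $V$ is a nonzero finite dimensional $K$-space. An $F$-linear map $\partial:R\to\End(V)$ is a \underline{$\rho$-derivation} if $\partial(fg)=\partial(f)\rho(g)+\rho(f)\partial(g)$. Its values on $x_1,\dots,x_m$ determine it and may be chosen freely. Note that finitely many operators on $V$ generate a finite dimensional $F$-algebra, since their matrix entries lie in a finite extension of $F$.

For $K$-algebras $A,P$ and a left $P$-module $V$, the matrix wreath product of \cite[\S2]{AAJZ} is
\[A\wr_VP=P+\Lin(V,V\otimes A).\]
A vector $u\in V$ and a linear map $\gamma:V\to A$ define the one-row matrix $c_\gamma:v\mapsto u\otimes\gamma(v)$. If $\dim V<\infty$, then $\Lin(V,V\otimes A)=\End(V)\otimes A$, and the action of $P$ on $V$ maps $A\wr_VP$ onto this algebra. We will work in this image. If $\gamma(V)=Ka$, then $c_\gamma=C\otimes a$ for an operator $C$ of rank one. The next lemma gives a condition under which adding such rows keeps a subalgebra small, however large $A$ is.

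\begin{lemma}\label{wreath}
Let $\sigma$ be a representation on $V$, let $C\in\End(V)$, and let $\mathcal A$ be the $F$-algebra generated by $\sigma(R)$ and $C$. Let $B\subseteq R$ be a subalgebra of level $e$. Suppose that some $\sigma(B)$-invariant subspace $W\subseteq V$ satisfies
\[\sigma(R(e))\,CV\subseteq W,\qquad C\,\sigma(R(e))\,W=(0).\]
Then for any $K$-algebra $A$ and any $a_1,\dots,a_m\in A$, the homomorphism
\[\pi:R\to\End(V)\otimes A,\qquad \pi(x_i)=\sigma(x_i)\otimes1+C\otimes a_i,\]
satisfies $\dim_F\pi(B)\leq(m+1)\dim_F\mathcal A$ and $\pi(B\cap\ker\sigma)^2=(0)$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of operators that vanish on $W$ and map $V$ into $W$. Then $\mathcal H^2=(0)$ and $\sigma(B)\mathcal H\sigma(B)\subseteq\mathcal H$. Let $\partial_i:R\to\mathcal A$ be the $\sigma$-derivation with $\partial_i(x_j)=\delta_{ij}C$. We claim that for all $b\in B$,
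\begin{equation}\label{linear}
\pi(b)=\sigma(b)\otimes1+\sum_{i=1}^m\partial_i(b)\otimes a_i,\qquad \partial_i(b)\in\mathcal H.
\end{equation}
For words $w,w'$ of length $\leq e$ the hypothesis gives $C\sigma(w)C=0$ and $\sigma(w)C\sigma(w')\in\mathcal H$. Hence (\ref{linear}) holds on $R(e)$, and so for $1$ and the generators of $B$. By the two properties of $\mathcal H$ it passes to products of elements of $B$. This proves the claim, and both assertions follow from it.
\end{proof}

We will also need the Schreier formula of J. Lewin \cite{Le}.

\begin{lemma}\label{lewin}
Let $I$ be an ideal of finite codimension $n\geq1$ in a free algebra $P$ of rank $d$ over a field. Then $I$ is generated as a left ideal by $(d-1)n+1$ elements $f_j$ of degree $\leq n$. For every $N\geq1$ the ideal $I^N$ has finite codimension and is generated as a left ideal by the products $f_{j_1}\cdots f_{j_N}$.
\end{lemma}

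\begin{proof}
Order the words by length and then lexicographically. The words that are not leading words of elements of $I$ form a basis $\mathcal B$ of $P$ modulo $I$. This set is closed under taking subwords, so its members have length $<n$. Among the $dn$ words $sb$, where $s$ is a generator and $b\in\mathcal B$, exactly $n-1$ lie in $\mathcal B$. From each of the others subtract its expression in the basis $\mathcal B$, and call the results $f_j$. The span of $\mathcal B$ together with $\sum_jPf_j$ is a left ideal containing $1$, so $I=\sum_jPf_j$.

Now $I^N=\sum_jI^{N-1}f_j$, which gives the generators of $I^N$. In particular, each $I^N/I^{N+1}$ is a finitely generated $P/I$-module and so is finite dimensional.
\end{proof}

\section{Deformations of irreducible representations}\label{S3}

Let $\rho$ be a representation on $V$ that is irreducible over $K$. Put $E=\End(V)$ and $X_i=\rho(x_i)$. By Burnside's theorem, $K\rho(R)=E$. Hence the finite dimensional $F$-algebra $\rho(R)$ is prime, and therefore simple.

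We call tuples $\xi^1,\dots,\xi^r\in E^m$ \underline{independent} if they are linearly independent modulo the space of inner tuples $([Y,X_1],\dots,[Y,X_m])$, $Y\in E$. The following lemma is an elementary form of the local description of representation varieties by L. Le Bruyn and C. Procesi \cite{LP}.

\begin{lemma}\label{deform}
Let $\xi^1,\dots,\xi^r$ be independent. Let $M$ be a nonzero finite dimensional $K$-space and let $T_1,\dots,T_r$ generate the $K$-algebra $\End(M)$. Then for all but finitely many $t\in K$ the representation
\[\rho_t(x_i)=X_i\otimes1+t\sum_\alpha\xi_i^\alpha\otimes T_\alpha\]
on $V\otimes M$ is irreducible.
\end{lemma}

\begin{proof}
We may replace $F$ by $K$. Let $\mathfrak m$ be the ideal of $K\langle y_1,\dots,y_r\rangle$ generated by the $y_\alpha$. Define a homomorphism $\varphi$ on $R$ by $\varphi(x_i)=X_i\otimes1+\sum_\alpha\xi_i^\alpha\otimes y_\alpha$. Then
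\[\varphi(f)\equiv\rho(f)\otimes1+\sum_\alpha\partial_\alpha(f)\otimes y_\alpha\pmod{E\otimes\mathfrak m^2},\]
where $\partial_\alpha$ is the $\rho$-derivation with $\partial_\alpha(x_i)=\xi_i^\alpha$.

The image of $\ker\rho$ in $E\otimes\mathfrak m/\mathfrak m^2$ is an $E$-subbimodule, so it equals $E\otimes H$ for a subspace $H$. If $H$ were proper, then a nontrivial combination of the $\partial_\alpha$ would vanish on $\ker\rho$. It would induce a derivation of $E$, which is inner, contrary to independence. So $H=\mathfrak m/\mathfrak m^2$.

Taking products, we find for every $Y\in E$ and every word $w$ in the $y_\alpha$, of length $j\geq0$, an element $f\in R$ with $\varphi(f)\in Y\otimes w+E\otimes\mathfrak m^{j+1}$. Then $t^{-j}\rho_t(f)$ is a polynomial in $t$ with constant term $Y\otimes w(T_1,\dots,T_r)$. Choose such polynomials so that their constant terms form a basis of $E\otimes\End(M)$. Their determinant is a nonzero polynomial, and $\rho_t$ is surjective whenever $t\neq0$ is not one of its roots.
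\end{proof}

For $u\in V$ and $\lambda\in V^*$ we identify $u\otimes\lambda$ with the operator $v\mapsto\lambda(v)u$. The next proof is the usual argument for commutators of rank one (cf. T. Laffey \cite{La}).

\begin{lemma}\label{rankone}
If $c=u\otimes\lambda\neq0$, then the $m$ tuples $(c,0,\dots,0)$, \dots, $(0,\dots,0,c)$ are independent.
\end{lemma}

\begin{proof}
Suppose that $YX_i-X_iY=\beta_ic$ for all $i$, where $\beta_i\in K$ and some $\beta_j\neq0$. After subtracting a scalar, $Y$ is singular and nonzero. If $\lambda(\ker Y)=(0)$, then $\ker Y$ is invariant under all $X_i$. Otherwise take $v\in\ker Y$ with $\lambda(v)\neq0$. Then $YX_jv=\beta_j\lambda(v)u$, so $u\in YV$ and $YV$ is invariant under all $X_i$. Both cases contradict irreducibility.
\end{proof}

\begin{lemma}\label{rank}
Let $\sigma,\sigma'$ be representations on the same space. Suppose that all operators $\sigma(x_i)-\sigma'(x_i)$ vanish on one subspace $V_0$ of codimension $n$. Then $\rank(\sigma(f)-\sigma'(f))\leq n\dim R(e)$ for all $f\in R(e)$.
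\end{lemma}

\begin{proof}
Consider the vectors $v$ such that $\sigma(w)v\in V_0$ for all words $w$ of length $<e$. They form a subspace of codimension $\leq n\dim R(e)$. By induction on length, $\sigma(w)$ and $\sigma'(w)$ agree on this subspace for all words of length $\leq e$.
\end{proof}

\section{Flat relations}\label{S4}

Let $\rho$ be an irreducible representation on $V$, $\dim V=k$. We say that an $F$-subspace $Q\subseteq\ker\rho$ is \underline{flat} at $\rho$ if there are subspaces $U\subseteq V$ and $U'\subseteq V^*$, each of codimension $\leq k/(16m)$, such that every $\rho$-derivation $\partial$ with $\partial(x_1),\dots,\partial(x_m)\in U\otimes U'$ vanishes on $Q$.

\begin{proposition}\label{step}
Let $D,e\geq1$ and $q=\dim R(D)$. Suppose that $k\geq16mq$ and that $Q\subseteq R(D)$ is flat at $\rho$. Then there exist a nonzero finite dimensional $K$-space $M$ and an integer $\Delta$ with the following property. For every $L\geq1$ there is an irreducible representation $\rho'$ on $V'=V\otimes M\otimes K^L$ such that
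\begin{enumerate}[(i)]
\item $\rho'(Q)=(0)$;
\item all operators $\rho'(x_i)-\rho(x_i)\otimes1\otimes1$ vanish on one subspace of codimension $\leq\frac2k\dim V'$;
\item for every subalgebra $B$ of level $e$ we have $\dim_F\rho'(B)\leq\Delta$, and $\rho'(B\cap\ker\rho)$ is nilpotent.
\end{enumerate}
\end{proposition}

The point is that $\Delta$ does not depend on $L$. We keep these hypotheses, and the notation $E,X_i$, until the end of the section.

Take $0\neq u\in U$. Since $\dim U'>q$, there is $0\neq\lambda\in U'$ with $\lambda(\rho(R(D))u)=(0)$. Put $c=u\otimes\lambda$ and
\begin{align*}
U_1&=\{v\in U\mid\lambda(\rho(R(D))v)=(0)\},\\
U_1'&=\{\mu\in U'\mid\mu(\rho(R(D))u)=(0)\}.
\end{align*}
Then $c\in U_1\otimes U_1'$, and both subspaces have codimension at most $k/(16m)+q\leq k/(8m)$. Hence $(U_1\otimes U_1')^m$ has dimension $\geq(m-\frac14)k^2$. Modulo inner tuples its dimension is $\geq(d-\frac14)k^2$. Since $m\leq k^2/4$, we can extend the $m$ tuples of Lemma \ref{rankone} to an independent system by tuples
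\[\xi^1,\dots,\xi^r\in(U_1\otimes U_1')^m,\qquad r\geq(d-\tfrac12)k^2.\]
Define a homomorphism $\varphi:R\to E\otimes K\langle y_1,\dots,y_r,z_1,\dots,z_m\rangle$ by
\[\varphi(x_i)=X_i\otimes1+\sum_{\alpha=1}^r\xi_i^\alpha\otimes y_\alpha+c\otimes z_i,\]
and let $\varphi_0$ be obtained from $\varphi$ by setting all $z_i=0$. We regard their values as $k\times k$ matrices.

\begin{lemma}\label{noz}
If $f\in Q$, then $\varphi(f)=\varphi_0(f)$, and the entries of this matrix have no constant or linear terms.
\end{lemma}

\begin{proof}
The constant term is $\rho(f)=0$. The coefficient of each variable is the value at $f$ of a $\rho$-derivation that maps all $x_i$ into $U\otimes U'$. It vanishes by flatness.

Now take a word of length $\geq2$ that contains some $z_i$. Its coefficient is a combination of products, each of which has a factor $c\rho(w)\eta$ or $\eta\rho(w)c$, where $w\in R(D)$ and $\eta\in U_1\otimes U_1'$. These factors are zero by the definition of $U_1$ and $U_1'$.
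\end{proof}

The Golod--Shafarevich theorem \cite{GS} will be used in the following form. An algebra with $r$ generators of degree $1$ and a finite set $\mathcal R$ of homogeneous defining relations of degree $\geq2$ is infinite dimensional, provided that
\begin{equation}\label{gs}
1-r\tau+\sum_{g\in\mathcal R}\tau^{\deg g}<0\quad\text{for some }0<\tau<1.
\end{equation}

\begin{lemma}\label{golod}
There exist a graded quotient $\Lambda=K\oplus\Lambda_1\oplus\Lambda_2\oplus\cdots$ of $K\langle y_1,\dots,y_r\rangle$ and an integer $\ell\geq0$ such that, for the homomorphism $\psi:R\to E\otimes\Lambda$ induced by $\varphi_0$,
\begin{enumerate}[(a)]
\item $\psi(Q)=(0)$;
\item $\psi(B)\subseteq E\otimes\Lambda_{\leq\ell}$ for every subalgebra $B$ of level $e$;
\item $\Lambda_jv\neq(0)$ for all $j\geq0$ and all $0\neq v\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau=1/((d-\frac34)k^2)$. Then $r\tau>1+\frac1{4d}$. We impose two families of relations, each of which contributes less than $\frac1{8d}$ to the sum in (\ref{gs}).

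The first family consists of the homogeneous components of the entries of $\varphi_0(f)$, where $f$ runs over a basis of $Q$. There are at most $qDk^2\leq q^2k^2$ of them, and they have degree $\geq2$ by Lemma \ref{noz}. Their contribution is at most $q^2k^2\tau^2\leq q^2/k^2<\frac1{8d}$.

For the second family, take commuting indeterminates $\zeta_{jw}$, where $1\leq j\leq d$ and $w$ runs over the words of length $\leq e$. Put $\Omega=K(\zeta)$ and $b_j=\sum_w\zeta_{jw}w\in\Omega\otimes_FR$, and extend $\rho,\varphi_0$ by $\Omega$-linearity. Let $I$ be the kernel of
\[\Omega\langle s_1,\dots,s_d\rangle\to\Omega\otimes E,\qquad s_j\mapsto\rho(b_j).\]
Its codimension is at most $k^2$. By Lemma \ref{lewin}, it is generated as a left ideal by elements $f_1,\dots,f_\nu$, where $\nu\leq(d-1)k^2+1$. Thus $\nu\tau<1$. We may assume that the coefficients of the $f_j$ lie in $K[\zeta]$.

The matrices $\Phi_j=\varphi_0(f_j(b_1,\dots,b_d))$ have no terms of degree $0$ in the $y_\alpha$. So an entry of $\Phi_{j_1}\cdots\Phi_{j_N}$ has degree $O(N)$ in $\zeta$, and its degrees in the $y_\alpha$ lie between $N$ and $O(N)$. Expand all entries of all these products in monomials in $\zeta$, and take the homogeneous components of the coefficients as relations. We get at most $p(N)\nu^N$ relations of degree $\geq N$, where $p$ is a fixed polynomial. Fix $N\geq2$ with $p(N)(\nu\tau)^N<\frac1{8d}$.

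Now (\ref{gs}) holds, so the two families define an infinite dimensional graded algebra $\Lambda$. It satisfies (a).

By Lemma \ref{lewin}, the $\Omega$-algebra generated by the $\psi(b_j)$ is a quotient of $\Omega\langle s_1,\dots,s_d\rangle/I^N$ and has finite dimension $n_0$. Any $n_0+1$ words in the $\psi(b_j)$ are therefore linearly dependent over $\Omega$. This is expressed by the vanishing of minors in $K[\zeta]$, so it persists under every specialization of $\zeta$. Thus $\dim_KK\psi(B)\leq n_0$ for every $B$ of level $e$. An algebra of dimension $\leq n_0$ is spanned by the words of length $<n_0$ in its generators, so (b) holds with $\ell=en_0$.

Finally, the elements $v\in\Lambda$ such that $\Lambda_jv=(0)$ for some $j$ form a graded ideal. It is proper because $\dim\Lambda=\infty$. Each $\Lambda_j$ is finite dimensional, so the quotient by this ideal satisfies (c). It inherits (a) and (b), and we take it as our $\Lambda$.
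\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Put $h=\ell+2e+1$ and $M_0=\Lambda_{\leq h-1}$. Choose a finite dimensional space $T\supseteq\Lambda_h$ with $\dim T\geq k\dim M_0$, and let $M=M_0\oplus T$. Let $v_1,\dots,v_n$ be a basis of $T$ with $v_1\in\Lambda_h$. Let $\theta\in M^*$ vanish on $M_0,v_1,\dots,v_{n-1}$, with $\theta(v_n)=1$. Define the following operators on $M$:
\begin{itemize}
\item $Y_\alpha$ is left multiplication by $y_\alpha$ on $M_0$, and zero on $T$;
\item $Z$ is zero on $M_0$ and on $v_n$, and $Zv_i=v_{i+1}$ for $i<n$;
\item $c_0(v)=\theta(v)\cdot1$, where $1\in\Lambda_0$.
\end{itemize}
The $Y_\alpha$ make $M$ a $\Lambda$-module, namely the direct sum of $\Lambda/\Lambda_{>h}$ and a trivial module. The operators $Y_\alpha,Z$ are strictly triangular in a common basis. Let $P$ be the $K$-algebra that they generate.

We have $P\cdot1=M$. We claim that $\theta(Pv)\neq(0)$ for every $0\neq v\in M$. If $v$ has a nonzero component in $T$, then $\theta(Z^iv)\neq0$ for some $i\geq0$. If $v\in M_0$ and its lowest homogeneous component has degree $j$, then $\Lambda_{h-j}v$, computed in $M$, is a nonzero subspace of $T$ by Lemma \ref{golod}(c). This proves the claim. It follows that $Pc_0P=\End(M)$, so $Y_\alpha,Z,c_0$ generate $\End(M)$.

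Put $C=c\otimes c_0$, an operator of rank one on $V\otimes M$, and
\[\sigma(x_i)=X_i\otimes1+t\sum_\alpha\xi_i^\alpha\otimes Y_\alpha+t\,\delta_{i1}\,c\otimes Z.\]
By Lemma \ref{deform} we can fix $t\neq0$ so that the representation $x_i\mapsto\sigma(x_i)+t\,\delta_{i2}\,C$ is irreducible. Let $\mathcal A$ be the $F$-algebra generated by $\sigma(R)$ and $C$, and put $\Delta=(m+1)\dim_F\mathcal A$.

Now let $L$ be given. The algebra $A=\End(K^L)$ has generators $T_1,\dots,T_m$. Apply Lemmas \ref{rankone} and \ref{deform} to the irreducible representation just found and the operator $C$. For a suitable $t'\in K$, the elements $a_i=t\,\delta_{i2}\cdot1+t'T_i$ of $A$ give an irreducible representation
\[\rho'(x_i)=\sigma(x_i)\otimes1+C\otimes a_i.\]
It is obtained from $\varphi$ by the following substitution in the image of $A\wr_MP$:
\[y_\alpha\mapsto tY_\alpha\otimes1,\qquad z_i\mapsto t\,\delta_{i1}\,Z\otimes1+c_0\otimes a_i.\]

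(i) The relations of $\Lambda$ are homogeneous, so the operators $tY_\alpha$ satisfy them. Lemmas \ref{noz} and \ref{golod}(a) now give $\rho'(Q)=(0)$.

(ii) The operators in question vanish on $\ker\lambda\otimes T\otimes K^L$. The codimension of this subspace, divided by $\dim V'$, is at most $\frac1k+\frac{\dim M_0}{\dim M}\leq\frac2k$.

(iii) Let $\psi_t$ be $\psi$ followed by the automorphism $y_\alpha\mapsto ty_\alpha$ of $\Lambda$. For a subalgebra $B$ of level $e$, let $W\subseteq V\otimes\Lambda$ be the span of $\psi_t(BR(e))(V\otimes1)$. By Lemma \ref{golod}(b),
\[W\subseteq V\otimes\Lambda_{\leq\ell+e}\subseteq V\otimes M_0.\]
If $f\in R(e)$, then $\sigma(f)$ and $\psi_t(f)$ agree on $V\otimes\Lambda_{\leq\ell+e}$ and map it into $V\otimes M_0$, because $Z$ vanishes on $M_0$ and $\ell+2e<h$. Consequently $W$ is $\sigma(B)$-invariant, $W$ contains $\sigma(R(e))(V\otimes1)$, and $\sigma(R(e))W\subseteq V\otimes M_0$. The operator $C$ has image in $V\otimes1$ and vanishes on $V\otimes M_0$. So Lemma \ref{wreath} applies, and
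\[\dim_F\rho'(B)\leq\Delta,\qquad\rho'(B\cap\ker\sigma)^2=(0).\]
Since $Y_\alpha,Z$ are strictly triangular, $\sigma(\ker\rho)$ is nilpotent. Hence a power of $B\cap\ker\rho$ lies in $B\cap\ker\sigma$, and (iii) follows.
\end{proof}

\section{Simple Algebras}\label{S5}
\setcounter{lemma}{1}

We will construct irreducible representations $\rho_1,\rho_2,\dots$ of dimensions $k_1,k_2,\dots$ and integers $1=D_1\leq D_2\leq\cdots$. Put
\[P_n=R(D_n)\cap\ker\rho_n,\qquad Q_n=P_1^2+\cdots+P_n^2,\qquad q_n=\dim R(2D_n),\]
where $P_j^2$ is the span of the products of two elements of $P_j$. Thus $Q_n\subseteq R(2D_n)$. We require that
\begin{equation}\label{ind}
k_n\geq2^{n+6}mq_n^2,\qquad\rho_n(Q_n)=(0),
\end{equation}
and that for $n\geq2$ the representation $\rho_n$ is obtained from $\rho_{n-1}$ by Proposition \ref{step}, with $L$ divisible by $n!$. In particular, $k_n\geq2k_{n-1}$. As $\rho_1$ we take any irreducible representation of sufficiently large dimension.

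\begin{lemma}\label{flat}
If $\rho_1,\dots,\rho_n$ meet these requirements, then $Q_n$ is flat at $\rho_n$.
\end{lemma}

\begin{proof}
For $j\leq n$ put $H_j=R(2D_j)\cap\ker\rho_j$. If $f\in H_j$, then Proposition \ref{step}(ii) and Lemma \ref{rank} give
\[\frac{\rank\rho_n(f)}{k_n}\leq\sum_{i=j}^{n-1}\frac{2q_j}{k_i}\leq\frac{4q_j}{k_j}.\]
Let $U$ be the common kernel of the operators in $\rho_n(H_1+\cdots+H_n)$, and let $U'$ be the annihilator of the sum of their images. Since $\dim H_j\leq q_j$, both have codimension at most
\[k_n\sum_{j=1}^n\frac{4q_j^2}{k_j}\leq\frac{k_n}{16m}.\]

Let $\partial$ be a $\rho_n$-derivation with all $\partial(x_i)\in U\otimes U'$, and let $g,g'\in P_j$. Then $\partial(gg')$ is a combination of operators
\[\rho_n(gw)\,\partial(x_i)\,\rho_n(w')\quad\text{and}\quad\rho_n(w)\,\partial(x_i)\,\rho_n(w'g'),\]
where $w,w'\in R(D_j)$. All of them vanish, because $gw$ and $w'g'$ lie in $H_j$.
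\end{proof}

Suppose that $\rho_1,\dots,\rho_n$ have been constructed. Let $J_n$ be the ideal of $R$ generated by the values of the standard polynomial of degree $2n$. By the Amitsur--Levitzki theorem \cite{AL}, this multilinear polynomial is an identity of $j\times j$ matrices over a field if and only if $j\leq n$. Since $k_n>n$, we have $\rho_n(J_n)\neq(0)$. The algebra $\rho_n(R)$ is simple, so there is an element
\[g_n\in\ker\rho_n\quad\text{with}\quad1-g_n\in J_n.\]
Choose $e_n\geq n$ so that $g_n\in R(e_n)$ and $\rho_n(R(e_n))=\rho_n(R)$.

By (\ref{ind}) and Lemma \ref{flat}, Proposition \ref{step} applies to $\rho_n$ with $Q=Q_n$, $D=2D_n$, $e=e_n$. Let $\Delta_n$ be the resulting bound, and put $D_{n+1}=D_n+e_n\Delta_n$. This determines $q_{n+1}$. Only now do we choose $L$, as a multiple of $(n+1)!$ that exceeds $2^{n+7}mq_{n+1}^2$, and we put $\rho_{n+1}=\rho'$. This representation annihilates $Q_n$ by Proposition \ref{step}(i), and $P_{n+1}$ by definition. So (\ref{ind}) holds for $n+1$, and the construction continues.

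Let $\bar R$ be the quotient of $R$ by the ideal generated by $\bigcup_nQ_n$. The spaces $Q_n$ increase and each of them generates a proper ideal, so $\bar R\neq(0)$.

\begin{lemma}\label{finite}
Let $B\subseteq R$ be a subalgebra of level $e_n$. Then the image of $B$ in $\bar R$ is finite dimensional, and the image of $B\cap\ker\rho_n$ is nilpotent.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_d\in R(e_n)$ generate $B$. Let $I$ be the kernel of the homomorphism $F\langle s_1,\dots,s_d\rangle\to\rho_{n+1}(B)$, $s_j\mapsto\rho_{n+1}(b_j)$. By Proposition \ref{step}(iii) its codimension is at most $\Delta_n$. So the generators $f_j$ of Lemma \ref{lewin} have degree $\leq\Delta_n$, and $f_j(b_1,\dots,b_d)\in P_{n+1}$.

The products $f_if_j$ generate $I^2$, and their values at $b_1,\dots,b_d$ lie in $Q_{n+1}$. Hence the image of $B$ in $\bar R$ is a quotient of the finite dimensional algebra $F\langle s_1,\dots,s_d\rangle/I^2$, and the image of $B\cap\ker\rho_{n+1}$ has square zero. By Proposition \ref{step}(iii), a power of $B\cap\ker\rho_n$ lies in $B\cap\ker\rho_{n+1}$.
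\end{proof}

\begin{proof}[Proof of Theorem 5.1]
Let $S$ be the quotient of $\bar R$ by a maximal ideal. It is a simple algebra with $1$ on $d+1$ generators. Since $e_n\geq n$, Lemma \ref{finite} shows that $S$ is $d$-finite.

Suppose that $\dim_FS=n<\infty$. Then $S$ embeds in $M_n(F)$, so $J_n$ maps to $0$ and $g_n$ maps to $1$ in $S$. But Lemma \ref{finite}, applied to the subalgebra generated by $g_n$, says that the image of $g_n$ is nilpotent. This contradiction shows that $S$ is infinite dimensional.
\end{proof}

\begin{remark*}
A finite dimensional division algebra of characteristic zero is generated by two elements. By induction on the number of generators, a $3$-finite division algebra of characteristic zero is therefore locally finite dimensional. So ``simple algebra'' cannot be replaced by ``division algebra'' in Theorem 5.1.
\end{remark*}

\section{Simple Groups and Simple Lie Algebras}\label{S6}
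\setcounter{lemma}{2}

In this section $S$ is the algebra of \S\ref{S5}, constructed with $9d$ in place of $d$. Any $d$ matrices in $M_3(S)$ have $9d$ entries in all, so the algebra $M_3(S)$ is $d$-finite. We write $E_{ij}$ for the matrix units of $M_3(S)$.

\begin{lemma}\label{chain}
If $F=\mathbb F_2$, then $S$ contains a chain of subalgebras $S_1\subseteq S_2\subseteq\cdots$ with $S_n\cong M_{k_n}(F)$.
\end{lemma}

\begin{proof}
The finite simple algebra $\rho_n(R)$ has an irreducible representation of dimension $k_n$ over $K$. So it is a $k_n\times k_n$ matrix algebra over a finite field, and it contains $M_{k_n}(F)$. The latter is $2$-generated, so it equals $\rho_n(B)$ for a subalgebra $B$ of level $e_n$. By Lemma \ref{finite}, the image of $B$ in $S$ has a nilpotent ideal with quotient $M_{k_n}(F)$. Matrix units lift modulo a nilpotent ideal, so we get a subalgebra $S_n\cong M_{k_n}(F)$ that contains the identity of $S$.

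It remains to arrange the inclusions. Since $k_n$ divides $k_{n+1}$, the algebra $S_{n+1}$ has a subalgebra $S_n'\cong M_{k_n}(F)$. Together $S_n$ and $S_{n+1}$ generate a $4$-generated, hence finite dimensional, algebra. By the Krull--Schmidt theorem, two copies of $M_{k_n}(F)$ that contain the identity of a finite dimensional algebra are conjugate in it. So for $n=1,2,\dots$ in turn we can replace $S_{n+1}$ by a conjugate that contains $S_n$.
\end{proof}

\begin{proof}[Proof of Theorem 6.1]
Let $F=\mathbb F_2$. Let $\Gamma=\EL_3(S)$ be the group generated by the matrices $t_{ij}(a)=1+aE_{ij}$, where $i\neq j$ and $a\in S$. For distinct $i,j,l$ we have
\[t_{ij}(a)t_{ij}(b)=t_{ij}(a+b),\qquad[t_{ij}(a),t_{jl}(b)]=t_{il}(ab).\]
Hence $\Gamma$ is generated by the finitely many $t_{ij}(a)$ in which $a$ is $1$ or a generator of $S$. Any $d$ elements of $\Gamma$ lie in a finite subring of $M_3(S)$. The semigroup that they generate is then a finite subsemigroup of a group, so it is a finite group. Thus $\Gamma$ is $d$-finite.

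Suppose that a normal subgroup of $\Gamma$ contains $t_{12}(a)$ with $a\neq0$. Then for all $b,b'\in S$ it contains
\[[t_{21}(b'),[t_{12}(a),t_{23}(b)]]=t_{23}(b'ab).\]
Since $S$ is simple, it contains $t_{23}(S)$. The permutation matrices lie in $\Gamma$, so this normal subgroup is $\Gamma$ itself.

Being finitely generated, $\Gamma$ has a maximal proper normal subgroup. Let $G$ be the quotient. It is finitely generated, simple and $d$-finite. By the last paragraph, the infinite group $t_{12}(S)$ embeds in $G$.

M. Ershov and A. Jaikin-Zapirain \cite{EJ} proved that for $n\geq3$ the group $\EL_n$ over any finitely generated associative ring with $1$ has property (T). So $\Gamma$ and its quotient $G$ have property (T).

For the last assertion we use regular representations, as P. Hall did in \cite{Ha}. With $S_n$ as in Lemma \ref{chain}, the groups $\Gamma_n=\EL_3(S_n)\cong\GL_{3k_n}(F)$ form a chain of simple subgroups of $\Gamma$. Their union is simple and contains $t_{12}(1)$, so it embeds in $G$. Each inclusion $\Gamma_n\subseteq\Gamma_{n'}$ comes from an embedding of matrix algebras that preserves $1$. It therefore turns a representation into a multiple of itself.

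Let $H$ be a countable locally finite group, written as the union of finite groups $\{1\}=H_1\subseteq H_2\subseteq\cdots$. Suppose that $H_j$ is embedded in $\Gamma_n$ by a multiple of its regular representation. Choose $n'>n$ such that $|H_{j+1}|$ divides $k_{n'}$, and embed $H_{j+1}$ in $\Gamma_{n'}$ by a multiple of its regular representation. The two resulting representations of $H_j$ in $\Gamma_{n'}$ are free $FH_j$-modules of the same dimension. So after a conjugation the new embedding extends the old one. In the limit we obtain an embedding of $H$ in $G$.
\end{proof}

\begin{proof}[Proof of Theorem 6.2]
Let $\mathfrak L$ be the Lie subalgebra of $M_3(S)$ generated by the elements $aE_{ij}$, where $i\neq j$ and $a\in S$. It is $d$-finite. For distinct $i,j,l$ we have $[aE_{ij},bE_{jl}]=abE_{il}$, so $\mathfrak L$ is finitely generated.

As in the previous proof, an ideal that contains $aE_{12}$ with $a\neq0$ contains $SE_{23}$. Further brackets with matrix units show that it contains every $SE_{ij}$, $i\neq j$, so it equals $\mathfrak L$. Hence the infinite dimensional space $SE_{12}$ embeds in the quotient of $\mathfrak L$ by a maximal ideal. This quotient is the required algebra.
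\end{proof}

\begin{remark*}
The number $d+1$ of generators in Theorem 5.1 is the least possible. We do not know whether it can be attained in Theorem 6.1. Also, unlike Golod's groups, ours are not $p$-groups. In particular, we do not settle V. P. Shunkov's question on simple binary finite $2$-groups \cite[Problem 4.74]{Ko}.
\end{remark*}

\begin{thebibliography}{99}

\bibitem{AAJZ} A. Alahmadi, H. Alsulami, S. K. Jain, and E. Zelmanov, \emph{Matrix wreath products of algebras and embedding theorems}, Trans. Amer. Math. Soc. \textbf{372} (2019), 2389--2406.

\bibitem{AL} S. A. Amitsur and J. Levitzki, \emph{Minimal identities for algebras}, Proc. Amer. Math. Soc. \textbf{1} (1950), 449--463.

\bibitem{BS} J. P. Bell and L. W. Small, \emph{A question of Kaplansky}, J. Algebra \textbf{258} (2002), 386--388.

\bibitem{BSS} J. P. Bell, L. W. Small, and A. Smoktunowicz, \emph{Primitive algebraic algebras of polynomially bounded growth}, arXiv:1011.4133.

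\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem{Go1} E. S. Golod, \emph{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 273--276.

\bibitem{Go2} E. S. Golod, \emph{Some problems of Burnside type}, Proc. Internat. Congr. Math. (Moscow, 1966), Mir, Moscow, 1968, 284--289.

\bibitem{GS} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 261--272.

\bibitem{Gu} V. S. Guba, \emph{A finitely generated simple group with free $2$-generated subgroups}, Sibirsk. Mat. Zh. \textbf{27} (1986), no. 5, 50--67.

\bibitem{Gb} V. Gubarev, \emph{A simple construction of a simple nil ring}, arXiv:2610.05384.

\bibitem{Ha} P. Hall, \emph{Some constructions for locally finite groups}, J. London Math. Soc. \textbf{34} (1959), 305--319.

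\bibitem{Ko} E. I. Khukhro and V. D. Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{La} T. J. Laffey, \emph{Simultaneous triangularization of matrices: low rank cases and the nonderogatory case}, Linear and Multilinear Algebra \textbf{6} (1978), 269--305.

\bibitem{LP} L. Le Bruyn and C. Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. \textbf{317} (1990), 585--598.

\bibitem{Le} J. Lewin, \emph{Free modules over free algebras and free group algebras: the Schreier technique}, Trans. Amer. Math. Soc. \textbf{145} (1969), 455--465.

\bibitem{Ne} V. Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of intermediate growth}, Ann. of Math. (2) \textbf{187} (2018), 667--719.

\bibitem{Ol} A. Yu. Olshanskii, \emph{An infinite group with subgroups of prime orders}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 309--321.

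\bibitem{OA} OpenAI, \emph{A counterexample to Kurosh's division-ring problem}, preprint, September 2026, github.com/openai/math.

\bibitem{Os} D. Osin, \emph{Rank gradient of torsion groups}, Bull. Lond. Math. Soc. \textbf{43} (2011), 10--16.

\bibitem{SP} J.-C. Schlage-Puchta, \emph{A $p$-group with positive rank gradient}, J. Group Theory \textbf{15} (2012), 261--270.

\end{thebibliography}

\end{document}
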